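\documentclass[12pt,oneside,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CK}{\CC_K}
\newcommand{\PCK}{\PP^1(\CK)}
\newcommand{\ints}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\Dbar}{\overline{D}}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmblank}{Theorem}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Wandering Domains over Global Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$, we construct a postcritically finite polynomial
with coefficients in $\FF_p(t)$ whose Fatou set at the place $t=0$ has
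wandering components. Thus the analogue of Sullivan's theorem fails
over every global function field, at every place. The wandering disks
persist throughout an open subset of a linear family of polynomials.
\end{abstract}

\maketitle

A rational function $\phi$ of degree at least two over a complete,
algebraically closed valued field divides the projective line into two
parts. The {\em Fatou set} consists of the points near which the
iterates $\phi^n$ are equicontinuous, and the {\em Julia set} consists
of the rest. The function acts on the components of its Fatou set, and
a component that is not preperiodic is a {\em wandering domain}. Over
$\CC$ there are none, by a theorem of Sullivan \cite{Sul}. Over a
non-archimedean field, the answer depends on where the coefficients of
$\phi$ lie. In arithmetic dynamics they lie in a global field, and that
is the case we study here, in positive characteristic. The following
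notation will be in force throughout.
\begin{tabbing}
\hspace{1.0in} \= \kill
$p$ \> a prime number \\
$F$ \> the global field $\FF_p(t)$ \\
$K$ \> its completion $\FF_p((t))$ \\
$\CK$ \> the completion of an algebraic closure of $K$ \\
$|\cdot|$, $v$ \> the absolute value and valuation on $\CK$, with $v(t)=1$ \\
$\ints$ \> the closed unit disk of $\CK$
\end{tabbing}

Benedetto \cite{Ben1,Ben2} proved a version of Sullivan's theorem for
maps defined over a locally compact field, acting on the completion of
its algebraic closure. Call a critical point {\em wild} if its local
degree is divisible by the residue characteristic. In characteristic
zero, a map with no wild recurrent critical point in its Julia set has
no wandering domains. In characteristic $p$, the same is true of a map
with no wild critical point in its Julia set; see
\cite[Theorem~17.4]{Trends} for both statements. Benedetto suggested in
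\cite{Ben6} that no hypothesis on the critical points should be needed.
The problem appears, for all locally compact non-archimedean fields, as
Question~(1) of \cite{Ben5}.

Over larger fields, wandering domains do occur. Elementary examples
exist whenever the residue field is not algebraic over a finite field
\cite{Ben5}. In positive residue characteristic, Benedetto
\cite{Ben4,Ben6} found wandering domains in the family
$(1-a)z^{p+1}+az^p$, for a dense set of parameters with $|a|>1$. His
construction was extended by Fern\'andez \cite{Fer}, Nopal-Coello
\cite{Nop}, and Rivera-Letelier \cite{Riv2}, and Trucco \cite{Tru} gave
examples without wild ramification. Over $p$-adic fields,
Rivera-Letelier \cite{Riv1} produced the wild recurrent critical points
that a counterexample there would require. The parameters in
\cite{Ben4,Ben6,Riv1} are limits of infinitely many successive
corrections, and such a process gives no control over whether the
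result is algebraic. We know of no earlier example of a rational
function over a global field with a wandering domain at one of its
places. Our result supplies one.

\begin{thmblank}
For every prime $p$, there is a polynomial $\phi\in F[z]$ with the
following properties.
\begin{enumerate}
\item[a.] $\phi'\neq 0$, and every critical value of $\phi$ is a fixed
point. In particular, $\phi$ is postcritically finite.
\item[b.] There are disks $U_1,U_2,\ldots\subseteq\CK$ that lie in
wandering components of the Fatou set of $\phi$, no two of them in the
same grand orbit of components.
\item[c.] Let $r=p^7$. There is a nonzero $\Theta\in F[z]$ such that
statement~{\rm (b)} holds, with the same disks, for each of the
polynomials
$$\phi(z)+\Theta(z)\bigl(R_0(z^r)+zR_1(z^r)\bigr),
\qquad R_0,R_1\in\ints[z].$$
\end{enumerate}
\end{thmblank}

Given any global function field and any place of it, we may take $t$ to
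be a uniformizer at that place. The completed algebraic closure of the
local field is then $\CK$, so the Theorem provides a wandering domain
there. In particular, the answer to Question~(1) of \cite{Ben5} is yes
for every local field of positive characteristic. It matters that the
ambient field is $\CK$ and nothing larger: each disk $U_k$ contains
points algebraic over $F$. By the theorem quoted above, the maps
$(1-a)z^{p+1}+az^p$ with $a\in K$ have no such disks.

Part~(a) shows that Benedetto's characteristic zero theorem becomes
false in characteristic $p$, since no critical point in the Julia set
of $\phi$ is recurrent. The wandering domains come from a wild critical
point that is mapped to a repelling fixed point.

Part~(c) is what allows us to reach a global field. The proof makes no
successive corrections. It shows instead that finitely many linear
equations and inequalities on the coefficients force an infinite,
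aperiodic itinerary. As in \cite{Ben6}, that itinerary alternates
between wild contraction and expansion near a repelling fixed point. As
in \cite{Riv1}, we follow it in a linearizing coordinate at the fixed
point. The new ingredient is a cancellation. We build a sequence of
nearly affine branches of iterates of $\phi$, each of which runs through
its predecessor $3p$ times. An error in one branch is thus committed
$3p$ times in the next, and we arrange that the sum of these
contributions is smaller than the original error.

The argument uses the Frobenius map throughout, and it says nothing
about $\QQ_p$ or number fields. The degree of $\phi$ is very large, and
we have not tried to reduce it.

\section{Disks, power series, and Fatou components}
\label{sect:back}

We write $\Dbar_\rho(a)$ for the closed disk of radius $\rho$ about
$a$. The symbol $O(y)$ stands for an element of $\CK$ of absolute value
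at most $|y|$, and for real $\sigma$, the symbol $O(t^\sigma)$ stands
for an element of valuation at least $\sigma$. There are no implied
constants. Since $\CK$ is perfect, $t^\sigma$ is a well-defined element
of $\CK$ for $\sigma\in\ZZ[1/p]$. We use without comment the fact that
the supremum of a convergent power series on $\ints$ is the largest
absolute value of its coefficients. For this and other standard facts
of non-archimedean analysis, see \cite{BGR}.

We need only two facts from dynamics. Let $f\in\CK[z]$ have degree at
least two and nonempty Julia set. First, a disk whose forward images
all lie in one bounded set is contained in the Fatou set, by Hsia's
criterion \cite{Hs}. Second, the Fatou component of a Fatou point with
bounded orbit is a disk; see \cite[Theorem~5.4]{Ben3} and
\cite[Section~1]{Ben6}. The second fact holds for each of the notions
of component discussed in \cite{Ben6}, and so the Theorem does too.

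Fix the integers
\begin{equation}
\label{eq:const}
h=p^5,\qquad r=p^7,\qquad e=(p+1)r,\qquad \nu=2p-1,\qquad m=3p.
\end{equation}
Let $\cS$ be the class of convergent power series, on any closed disk
$\Dbar_\rho(a)$, of the form
$$g(z)=g_0\bigl((z-a)^r\bigr)+(z-a)\,g_1\bigl((z-a)^r\bigr).$$
Because $z\mapsto z^r$ is additive, this condition does not depend on
the center $a$. The class $\cS$ contains the affine maps. It is closed
under sums, compositions, uniform limits, and multiplication by $r$-th
powers. If $g\in\cS$ maps $\ints$ into $\ints$, then for all
$x\in\ints$,
\begin{equation}
\label{eq:class}
g(x)=g(0)+g'(0)x+O(x^r)
\qquad\text{and}\qquad
g'(x)=g'(0)+O(x^r).
\end{equation}

The following standard lemma will solve our systems of equations. Here
$\ints\langle X\rangle$ is the ring of power series in $X_1,\ldots,X_n$
whose coefficients lie in $\ints$ and tend to zero.

\begin{lemma}
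\label{lem:zero}
Let $\varpi\in\CK$ with $0<|\varpi|<1$, and let
$G_1,\ldots,G_n\in\ints\langle X\rangle$ satisfy
$G_i\equiv X_i^{k_i}\pmod{\varpi}$, where $k_i\geq 1$. Then
$G_1,\ldots,G_n$ have a common zero in $\ints^n$.
\end{lemma}

{\bf Proof of Lemma~\ref{lem:zero}.}
Let $I$ run over the multi-indices with $0\leq I_i<k_i$. The map
$$\bigoplus_I\ints\langle Y\rangle\to\ints\langle X\rangle,\qquad
(g_I)\mapsto\sum_I g_I(G_1,\ldots,G_n)X^I,$$
is bijective modulo $\varpi$. Both sides are torsion-free and
$\varpi$-adically complete, so the map is bijective. Hence
$\CK\langle X\rangle/(G_1,\ldots,G_n)$ has dimension $k_1\cdots k_n>0$.
Any of its maximal ideals gives a common zero.
\qed

\section{The model}
\label{sect:model}

No polynomial dynamical system appears in this section. We construct an
idealized pattern of orbits, which the polynomials of
Section~\ref{sect:family} will be shown to follow.

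Let $\zeta\in\overline{\FF}_p$ be a primitive $\nu$-th root of unity.
Choose $\omega_1,\ldots,\omega_{m-1}\in\overline{\FF}_p^{\,*}$ with
$$\omega_i^e=\zeta\quad(1\leq i<\nu),\qquad
\omega_i=1\quad(\nu<i<m-1),\qquad
\omega_{m-1}^h=1-\zeta^{-1},$$
and with $\omega_\nu$ determined by $\omega_1\cdots\omega_{m-1}=1$. Let
$\FF_q$ be a finite field containing all the $\omega_i$. Define
$$\ell=p^2r(q-1),\qquad P(x)=x^\ell\bigl(1+x^r+x^{e+1}\bigr),\qquad
\Pi(x)=t^{-\ell v(x)}P(x),$$
the last for $x\neq 0$ with $v(x)\in\ZZ[1/p]$. Then $P\in\cS$, and
$\Pi'(x)=t^{-\ell v(x)}x^{\ell+e}$.

We first choose the valuations at which the model orbits will lie. Put
$\kappa=e/h=p^2(p+1)$, so that $\kappa\geq 12$.

\begin{lemma}
\label{lem:seq}
There are an integer $J\geq 1$, a power $Q>1$ of $q$, and positive
numbers $s_n\in\ZZ[1/p]$ for $n\in\ZZ$, with the following properties.
We have $s_{n+J}=Qs_n$ for all $n$, and $s_n\in\ZZ$ for $n\geq 0$.
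Moreover, if we set
$$\Delta_n=s_{n+1}-s_n,\qquad u_n=\kappa\Delta_{n+1},\qquad
d_n=u_n-s_n+\Delta_n,$$
then for all $n$,
\begin{equation}
\label{eq:seq}
1<\frac{s_{n+1}}{s_n}<1.1,\qquad
1<\frac{\Delta_{n+1}}{\Delta_n}<1.1,\qquad
\frac{1}{16}<\frac{d_n}{\Delta_n}<\frac18 .
\end{equation}
\end{lemma}

{\bf Proof of Lemma~\ref{lem:seq}.}
For the real sequence $s_n=\gamma^n$, the ratio $d_n/\Delta_n$ equals
$\kappa\gamma+1-1/(\gamma-1)$. This tends to $-\infty$ as $\gamma$
decreases to $1$, and it equals $2$ at $\gamma=1+1/\kappa$. So
\eqref{eq:seq} holds for all $\gamma$ in some open subinterval of
$(1,1+1/\kappa)$. Choose such a $\gamma$ of the form $Q^{1/J}$, with
$Q$ a power of $q$. Let $s_n=\lfloor C\gamma^n\rfloor$ for
$0\leq n<J$, and extend by $s_{n+J}=Qs_n$. The inequalities
\eqref{eq:seq} are strict and depend only on $n$ modulo $J$, so they
hold when $C$ is large.
\qed

\smallskip
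Since $u_n=s_n-\Delta_n+d_n$ and $e\Delta_n=hu_{n-1}$, it follows from
\eqref{eq:seq} that
\begin{equation}
\label{eq:seq2}
0.9\,s_n<u_n<s_n-d_n,\qquad
0.8\,hs_n<e\Delta_n<hs_n-\tfrac12 h\Delta_n .
\end{equation}
For $1\leq i\leq m-1$, define
$$u_{n,i}=\begin{cases}
s_n-d_n & \text{if } i=\nu,\\
u_n & \text{if } i=m-1,\\
s_n & \text{otherwise.}
\end{cases}$$
Thus $\sum_i(s_n-u_{n,i})=\Delta_n$. Given elements $\eps_{n,i}$ and
$\theta_n$ of positive valuation, we write
$$x_{n,i}=\omega_i\,t^{u_{n,i}}(1+\eps_{n,i}),\qquad
x_{n,m}=x_{n+1,1},\qquad
\mu_n=t^{-es_n}(1+\theta_n),$$
and we let $L_n$ be the affine map
$$L_n(w)=x_{n,1}+\mu_n(w-1).$$

\begin{lemma}
\label{lem:orbit}
{\rm a.} We may choose $\eps_{n,i}$ and $\theta_n$, of positive
valuation, so that for all $n\in\ZZ$ we have
$\eps_{n+J,i}=\eps_{n,i}^Q$, $\theta_{n+J}=\theta_n^Q$, and
\begin{align}
L_n\bigl(\Pi(x_{n,i})\bigr)&=x_{n,i+1}\qquad(1\leq i\leq m-1),
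\label{eq:orbit}\\
1+\theta_{n+1}&=(1+\theta_n)^m\prod_{i=1}^{m-1}(1+\eps_{n,i})^{\ell+e}.
\label{eq:theta}
\end{align}

{\rm b.} Fix such a choice, and let $k\geq 1$. Put $b_n=2s_n$ if $kJ$
divides $n$, and $b_n=2s_n-\Delta_n$ otherwise. Then there are points
$y_n\in\CK$ such that
$$v(y_n)=b_n\qquad\text{and}\qquad
L_{n+1}\bigl(\Pi(y_n)\bigr)=y_{n+1}\qquad\text{for all }n.$$
\end{lemma}

{\bf Proof of Lemma~\ref{lem:orbit}.}
(a) Take as unknowns the $\eps_{n,i}$ and $\theta_n$ with $0\leq n<J$,
ranging over the polydisk $v(\eps_{n,i}),v(\theta_n)\geq s_n/p^3$.
Define the others by periodicity. The equations of index $n+J$ are the
$Q$-th powers of those of index $n$, so we need only solve those with
$0\leq n<J$.

Writing $\eps=\eps_{n,i}$ and $x=x_{n,i}$, equation \eqref{eq:orbit}
says that
\begin{equation}
\label{eq:eps}
\bigl(1+\eps^{p^2r}\bigr)^{q-1}\bigl(1+x^r+x^{e+1}\bigr)
=1+\frac{x_{n,i+1}-x_{n,1}}{\mu_n}.
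\end{equation}
On the polydisk, the supremum of $|\eps^{p^2r}|$ is $|t|^{rs_n/p}$,
whereas $x^r=O(t^{0.9rs_n})$ and the right side is $1+O(t^{es_n})$. So
\eqref{eq:eps} equates $\eps^{p^2r}$ with a power series in the
unknowns of strictly smaller supremum.

Since $p$ divides both $m$ and $\ell+e$, the right side of
\eqref{eq:theta} is $1+O(t^{s_n/p^2})$. As $ps_n>s_{n+1}$, that
equation likewise equates $\theta_{n+1}$ with a series of strictly
smaller supremum. (For $n=J-1$, read $\theta_0^Q$ for $\theta_{n+1}$.)
After rescaling the unknowns and the equations, Lemma~\ref{lem:zero}
gives a solution.

(b) Put $y_n=t^{b_n}(1+\eps_n)$, with $\eps_{n+kJ}=\eps_n^{Q^k}$ and
$v(\eps_n)\geq s_n/p^3$. The $kJ$ equations to be solved have the form
\eqref{eq:eps}, with $x=y_n$ and with right side $1+O(t^{es_n})$. The
same argument applies.
\qed

\smallskip
We fix the choice in part~(a) for the rest of the paper. The derivative
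of $L_n\circ\Pi$ at $x_{n,i}$ is
\begin{equation}
\label{eq:lambda}
\lambda_{n,i}=\mu_n\Pi'(x_{n,i})
=\omega_i^e\,t^{e(u_{n,i}-s_n)}(1+\theta_n)(1+\eps_{n,i})^{\ell+e}.
\end{equation}
Let $\Lambda_{n,i}=\lambda_{n,i}\lambda_{n,i+1}\cdots\lambda_{n,m-1}$
for $1\leq i\leq m$, with $\Lambda_{n,m}=1$. By \eqref{eq:theta} and
\eqref{eq:lambda},
\begin{equation}
\label{eq:Lambda}
\Lambda_{n,1}=\frac{\mu_{n+1}}{\mu_n},\qquad
v(\Lambda_{n,i})=\begin{cases}
-e\Delta_n & \text{if } 1\leq i\leq\nu,\\
-e(\Delta_n-d_n) & \text{if } \nu<i<m.
\end{cases}
\end{equation}
So each $\Lambda_{n,i}$ has absolute value at least $1$. The main point
of the construction is that their sum is small.

\begin{lemma}
\label{lem:cancel}
For every $n$, we have
$\Lambda_{n,1}+\cdots+\Lambda_{n,m}=O\bigl(t^{h\Delta_n/2}\bigr)$.
\end{lemma}

{\bf Proof of Lemma~\ref{lem:cancel}.}
We first find the leading term of $\eps=\eps_{n,i}$. Write $x=x_{n,i}$
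and $u=u_{n,i}$. Since $e\geq 3r$ and $u\leq s_n$, equation
\eqref{eq:eps} gives $(1+\eps^{p^2r})^{q-1}=1-x^r+O(x^{2r})$. Hence
$\eps^{p^2r}=x^r(1+O(x^r))$, and $v(\eps)=u/p^2$. Taking $r$-th roots,
$$\eps^{p^2}=x\bigl(1+O(x)\bigr)
=\omega_it^u\bigl(1+O(t^{u/p^2})\bigr).$$
Raise this to the power $h$, and note that
$(\ell+e)/r\equiv 1\pmod p$. We obtain
\begin{equation}
\label{eq:epsr}
(1+\eps_{n,i})^{\ell+e}=1+\eps^r+O(\eps^{2r})
=1+\omega_i^h\,t^{hu}\bigl(1+O(t^{hu/p^2})\bigr).
\end{equation}

Next we find the leading term of $\theta_n$. By \eqref{eq:theta} and
\eqref{eq:epsr},
$$v(\theta_{n+1})\geq\min\{2v(\theta_n),hu_n\}.$$
The ratios $v(\theta_{n+1})/(hu_n)$ are positive and periodic in $n$.
Since $u_n<1.1u_{n-1}$, their minimum $\sigma$ satisfies
$\sigma\geq\min\{1.8\sigma,1\}$, and so $\sigma\geq 1$.

It follows that $(1+\theta_n)^m=1+O(t^{1.8hu_n})$. For $i\neq m-1$, we
have
$$u_{n,i}-u_n\geq\Delta_n-2d_n>\Delta_{n+1}/2.$$
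Also $0.8u_n>u_n/p^2>\Delta_{n+1}$. Thus the factor with $i=m-1$
dominates in \eqref{eq:theta}, up to a relative error of
$O(t^{h\Delta_{n+1}/2})$. Since $hu_n=e\Delta_{n+1}$, a shift of index
gives
\begin{equation}
\label{eq:thetalead}
\theta_n=(1-\zeta^{-1})\,t^{e\Delta_n}
\bigl(1+O(t^{h\Delta_n/2})\bigr).
\end{equation}

Now fix $n$ and drop it from the notation. For $i<\nu$, equations
\eqref{eq:lambda} and \eqref{eq:epsr} give
$\lambda_i=\zeta(1+\theta)+O(t^{hs})$. Because $\zeta^\nu=1$ and
$\nu\equiv-1\pmod p$, we get
\begin{align*}
\frac{\Lambda_1+\cdots+\Lambda_\nu}{\Lambda_1}
&=\frac{(1+\theta)^{-\nu}-1}{\zeta^{-1}(1+\theta)^{-1}-1}+O(t^{hs})\\
&=\frac{\theta}{\zeta^{-1}-1}+O(\theta^2)+O(t^{hs})
=-t^{e\Delta}\bigl(1+O(t^{h\Delta/2})\bigr),
\end{align*}
using \eqref{eq:thetalead} and \eqref{eq:seq2} in the last step. By
\eqref{eq:Lambda} and \eqref{eq:thetalead}, we have
$\Lambda_1=t^{-e\Delta}(1+O(t^{e\Delta}))$. Therefore
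$$\Lambda_1+\cdots+\Lambda_\nu=-1+O(t^{h\Delta/2}),$$
and the $-1$ cancels $\Lambda_m=1$.

There remain the $p$ terms $\Lambda_{\nu+1},\ldots,\Lambda_{m-1}$.
Since $\lambda_i=1+O(t^{e\Delta})$ for $\nu<i<m-1$, their sum is
$$\Lambda_{m-1}\bigl(p+O(t^{e\Delta})\bigr)=O(t^{ed}).$$
Finally, $ed>\kappa h\Delta/16>h\Delta/2$.
\qed

\begin{remark}
Each term of $P$ has a role. The inseparable term $x^\ell$ makes
\eqref{eq:orbit} solvable for the valuations and leading coefficients
we have prescribed. The term $x^{\ell+r}$ produces the small deviation
\eqref{eq:thetalead}, which is what cancels $\Lambda_m$. The term
$x^{\ell+e+1}$ supplies the derivative. That derivative is an $r$-th
power, so it changes very little when $x$ is perturbed.
\end{remark}

\section{The family}
\label{sect:family}

Put
$$c=1/t,\qquad N=\ell+2e,\qquad \delta=|t|^{(e+r)s_0}.$$
We call a polynomial $f\in\CK[z]$ {\em admissible} if $f\in\cS$ and,
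for all $|x|\leq|t|$,
\begin{equation}
\label{eq:adm}
\begin{aligned}
|f(x)-x/t|&\leq\delta|x|^N,\\
|f(c+x)-P(x)|&\leq\delta|x|^N,\\
|f(1+x)-c-L_0(1+x)|&\leq\delta.
\end{aligned}
\end{equation}
These conditions concern three disjoint disks, centered at $0$, $c$,
and $1$. The point $0$ is a repelling fixed point of $f$, and $c$ is a
wild critical point with $f(c)=0$. Both therefore lie in the Julia set.
Of the maps $L_n$, only $L_0$ appears in the definition.

For the rest of this section and the next, fix an admissible $f$. We
begin with the usual linearization at $0$.

\begin{lemma}
\label{lem:lin}
There is a bijection $\Psi:\ints\to\ints$ in the class $\cS$, with
analytic inverse, such that $|\Psi(w)-w|\leq\delta|w|^N$ for
$w\in\ints$, and $f(\Psi(w))=\Psi(w/t)$ for $|w|\leq|t|$.
\end{lemma}

{\bf Proof of Lemma~\ref{lem:lin}.}
On $\Dbar_{|t|}(0)$, the map $f$ multiplies all distances by
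$|t|^{-1}$. Thus the functions $\Psi_j(w)=f^j(t^jw)$, which lie in
$\cS$, satisfy
$$|\Psi_{j+1}(w)-\Psi_j(w)|=|t|^{-j}\,|f(t^{j+1}w)-t^jw|
\leq\delta\,|t|^{(j+1)N-j}|w|^N$$
on $\ints$. Their limit $\Psi$ satisfies the stated inequality and
functional equation. It is invertible because $\delta<1$.
\qed

\smallskip
Suppose $u=v(x)$ is a positive integer. Then $|f(c+x)|=|t|^{\ell u}$,
so the orbit of $c+x$ takes $1+\ell u$ steps to reach absolute value
$1$. More precisely,
\begin{equation}
\label{eq:T}
f^{1+\ell u}(c+x)=\Psi(T(x)),\qquad\text{where}\qquad
T(x)=t^{-\ell u}\,\Psi^{-1}\bigl(f(c+x)\bigr),
\end{equation}
and the intermediate points lie in $\ints$. The next lemma compares $T$
with its model $\Pi$.

\begin{lemma}
\label{lem:pass}
Let $n\geq 0$, and let $x_0\in\CK$ be a point whose valuation is an
integer in $[0.9s_n,2s_n]$. If $x=x_0+O(t^{hs_n/4})$, then
\begin{align*}
T(x)&=\Pi(x_0)+\Pi'(x_0)(x-x_0)+O\bigl(t^{es_{n+1}+rs_n}\bigr),\\
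T'(x)&=\Pi'(x_0)\bigl(1+O(t^{rs_n})\bigr).
\end{align*}
\end{lemma}

{\bf Proof of Lemma~\ref{lem:pass}.}
Note that $v(x)=v(x_0)$. By \eqref{eq:adm} and Lemma~\ref{lem:lin}, the
power series $\Psi^{-1}(f(c+x))-P(x)$ is $O(x^N)$ on $\Dbar_{|t|}(0)$.
Its derivative is therefore $O(x^{N-1})$. Hence
$$T(x)=\Pi(x)+O(x^{2e}),\qquad
T'(x)=\Pi'(x)\bigl(1+O(x^{e-1})\bigr).$$
These errors are within the stated bounds, because $e\geq 3r$.

Let $\eta=((x-x_0)/x_0)^r$, so that $x^r=x_0^r(1+\eta)$. Since $r$
divides $\ell$ and $e$,
$$P(x)=x_0^\ell\bigl(1+x_0^r+x\,x_0^e+O(\eta)\bigr),\qquad
P'(x)=P'(x_0)\bigl(1+O(\eta)\bigr).$$
It remains only to observe that
$$v(\eta)\geq(h/4-2)\,rs_n\geq\bigl(1.1(p+1)+1\bigr)rs_n
\geq es_{n+1}+rs_n.$$
\qed

\section{Mapping properties of the iterates}
\label{sect:iter}

Define integers $\tau_n$ and power series $B_n$ on $\ints$, for
$n\geq 0$, by
$$\tau_0=1,\qquad
\tau_{n+1}=m\tau_n+\sum_{i=1}^{m-1}(1+\ell u_{n,i}),\qquad
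B_n=f^{\tau_n}\circ\Psi\circ L_n^{-1}-c.$$
Each $B_n$ lies in $\cS$. It measures the discrepancy between the
branch $f^{\tau_n}\circ\Psi-c$ and its model $L_n$. We now show that
the discrepancy at $0$ dies out, whichever admissible $f$ we started
with.

\begin{lemma}
\label{lem:main}
For every $n\geq 0$:
\begin{enumerate}
\item[a.] $B_n(\ints)\subseteq\ints$.
\item[b.] $B_n(0)=O(t^{hs_n/2})$, and $B_n'(0)=1+O(t^{2hs_n})$.
\item[c.] If $z\in\Psi(L_n^{-1}(\ints))$ and $0\leq j<\tau_n$, then
$v(f^j(z)-c)\leq s_n$.
\end{enumerate}
\end{lemma}

{\bf Proof of Lemma~\ref{lem:main}.}
By Lemma~\ref{lem:lin} and the last line of \eqref{eq:adm}, we have
$|B_0(x)-x|\leq\delta|\mu_0|=|t|^{rs_0}$ on $\ints$. This gives (a) and
(b) for $n=0$. Statement (c) for $n=0$ holds because $v(z-c)=-1$ for
all $z\in\ints$.

Assume the lemma for some $n$. Write $s=s_n$ and $s'=s_{n+1}$, and drop
the subscript $n$ from $\Delta_n$, $d_n$, $x_{n,i}$, $\lambda_{n,i}$,
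and $\Lambda_{n,i}$. Put $\alpha=B_n(0)$ and $\beta=B_n'(0)-1$. Since
$r\geq 4h$, it follows from \eqref{eq:class} that
\begin{equation}
\label{eq:Bn}
B_n(X)=X+\alpha+O(t^{2hs}),\qquad B_n'(X)=1+\beta+O(t^{3hs})
\end{equation}
whenever $v(X)\geq 0.9s$.

Given $x\in\ints$, define
$$X_1=L_n\bigl(L_{n+1}^{-1}(x)\bigr),\qquad Y_i=B_n(X_i),\qquad
X_{i+1}=L_n\bigl(T(Y_i)\bigr).$$
We claim that $X_1,\ldots,X_m$ are defined, and that
\begin{equation}
\label{eq:claim}
\Lambda_i(X_i-x_i)=x-x_m+\alpha(\Lambda_1+\cdots+\Lambda_{i-1})
+O(t^{hs}).
\end{equation}
For $i=1$ this holds with no error term, because
$\Lambda_1=\mu_{n+1}/\mu_n$.

Suppose \eqref{eq:claim} holds for some $i<m$. By \eqref{eq:Lambda},
$$v(X_i-x_i)\geq\min\bigl\{e(\Delta-d),\ hs/2-ed\bigr\}\geq hs/4,$$
where we have used $d<\Delta/8$ and \eqref{eq:seq2}. Thus
$v(X_i)=u_{n,i}\geq 0.9s$, and \eqref{eq:Bn} gives
$$Y_i=X_i+\alpha+O(t^{2hs})=x_i+O(t^{hs/4}).$$
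In particular $v(Y_i)=u_{n,i}$, and Lemma~\ref{lem:pass} applies with
$x_0=x_i$. Together with \eqref{eq:orbit}, it yields
$$X_{i+1}-x_{i+1}=\lambda_i\bigl(X_i-x_i+\alpha+O(t^{2hs})\bigr)
+O(t^{rs}).$$
Multiply by $\Lambda_{i+1}$. Every $\Lambda_j$ has valuation at least
$-hs$, so we obtain \eqref{eq:claim} for $i+1$. The claim follows.

Now take $i=m$ in \eqref{eq:claim}. By Lemma~\ref{lem:cancel},
$$v\bigl(\alpha(\Lambda_1+\cdots+\Lambda_m)\bigr)
\geq hs/2+h\Delta/2=hs'/2.$$
Since $\Lambda_m=1$, we conclude that
\begin{equation}
\label{eq:Xm}
X_m=x-\alpha+O(t^{hs'/2}).
\end{equation}

So all the $X_i$ lie in $\ints$. Let $z_i=\Psi(L_n^{-1}(X_i))$. Then
$z_1=\Psi(L_{n+1}^{-1}(x))$ and $f^{\tau_n}(z_i)=c+Y_i$. For $i<m$,
equation \eqref{eq:T} shows that another $1+\ell u_{n,i}$ steps carry
$c+Y_i$ to $z_{i+1}$. Therefore
$$B_{n+1}(x)=B_n(X_m)\in\ints,$$
which proves (a). This description of the orbit also proves (c),
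because $v(Y_i)\leq s$ for $i<m$.

For (b), set $x=0$. Then $v(X_m)\geq hs/2$, so \eqref{eq:Bn} and
\eqref{eq:Xm} give
$$B_{n+1}(0)=X_m+\alpha+O(t^{2hs})=O(t^{hs'/2}).$$
By the chain rule, \eqref{eq:Bn}, and Lemma~\ref{lem:pass},
$$B_{n+1}'(0)=\frac{1}{\Lambda_1}\prod_{i=1}^{m}B_n'(X_i)
\prod_{i=1}^{m-1}\mu_nT'(Y_i)=(1+\beta)^m+O(t^{3hs}).$$
As $p$ divides $m$, we have $(1+\beta)^m=1+O(\beta^p)=1+O(t^{4hs})$.
Since $3hs>2hs'$, the induction is complete.
\qed

\section{Proof of the Theorem}

We first show that every admissible polynomial has wandering domains.
We then find a polynomial over $F$ that is conjugate to an admissible
one, and finally we adjust its critical values.

\subsection{The wandering disks}
\label{ssec:wander}
Fix $k\geq 1$, and let $b_n$ and $y_n$ be as in
Lemma~\ref{lem:orbit}.b. For $n\geq 0$, define the disk
$$V_{k,n}=\bigl\{c+x : v(x-y_n)\geq hs_n/2\bigr\}.$$
These disks depend only on the model. We claim that for every
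admissible $f$,
\begin{equation}
\label{eq:step}
f^{1+\ell b_n+\tau_{n+1}}(V_{k,n})\subseteq V_{k,n+1}.
\end{equation}
Indeed, let $c+x\in V_{k,n}$, and put $X=L_{n+1}(T(x))$. Since
$b_n>1.9s_n$, we have
$$v\bigl(\mu_{n+1}\Pi'(y_n)\bigr)=e(b_n-s_{n+1})>0.8\,es_n>rs_n.$$
Lemma~\ref{lem:pass} therefore gives $X=y_{n+1}+O(t^{rs_n})$. By
\eqref{eq:T}, the iterate in \eqref{eq:step} sends $c+x$ to
$c+B_{n+1}(X)$. By Lemma~\ref{lem:main} and \eqref{eq:class},
$$B_{n+1}(X)=X+O(t^{hs_{n+1}/2})=y_{n+1}+O(t^{hs_{n+1}/2}).$$
This proves \eqref{eq:step}.

Thus no point of $V_{k,0}$ escapes to $\infty$. The non-escaping points
of $f$ form a bounded invariant set, so $V_{k,0}$ lies in the Fatou
set.

To a Fatou point $z$ with bounded orbit, attach the sequence
\begin{equation}
\label{eq:itin}
v\bigl(f^j(z)-c\bigr),\qquad j\geq 0.
\end{equation}
The Fatou component of each $f^j(z)$ is a disk that omits the Julia
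point $c$, and the distance to $c$ is constant on such a disk. So
\eqref{eq:itin} depends only on the component of $z$. In particular, it
is eventually periodic if that component is preperiodic.

For $z\in V_{k,0}$, the sequence \eqref{eq:itin} takes the values
$b_0,b_1,b_2,\ldots$ in turn, and so it is unbounded. Hence $V_{k,0}$
lies in a wandering component.

Between the terms $b_n$ and $b_{n+1}$, all terms are at most
$s_{n+1}<b_n$, by \eqref{eq:T} and Lemma~\ref{lem:main}.c. Moreover,
$$2s_{n-1}<2s_n-\Delta_n<2s_n.$$
So the $b_n$ are exactly the successive record values of
\eqref{eq:itin}, and $2s_n$ is a record value if and only if $kJ$
divides $n$. If two unbounded sequences agree after shifts, then they
have the same record values, with finitely many exceptions. Therefore
the disks $V_{k,0}$, for $k\geq 1$, belong to distinct grand orbits of
components.

\subsection{Choosing the coefficients}
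\label{ssec:coef}
The separable closure of $K$ is dense in $\CK$. Hence there is a finite
separable extension $E/K$, say of degree $D$, that contains points
within distance $\delta$ of both $x_{0,1}$ and $\mu_0$. By Krasner's
lemma, $E=K(\xi)$ for some nonzero $\xi\in\ints$ whose minimal
polynomial over $K$ lies in $F[z]$. (See \cite[Section~3.4]{BGR} for
both facts.) The field $F'=F(\xi)$ is dense in $E$. So there is an
affine map $L^*\in F'[w]$ with $|L^*-L_0|\leq\delta$ on $\ints$.

For $\rho\in F^*$, let $\psi(z)=\xi+\rho z$. Let
$\cA=\{\psi(0),\psi(1),\psi(c)\}$, and let $\cB$ be the set of all
conjugates over $K$ of points of $\cA$. For $a\in\cB$, put
$W_a=\Dbar_{|\rho t|}(a)$. We fix $\rho$ so small that $\cB$ has $3D$
elements and the disks $W_a$ are pairwise disjoint subsets of
$\ints\setminus\{0\}$.

\begin{lemma}
\label{lem:approx}
Let $\eta>0$, and for each $a\in\cA$, let $g_a\in F'[z]$ be a
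polynomial in $\cS$. Then there is a polynomial $g\in F[z]$ in $\cS$
such that
$$|g(z)-g_a(z)|\leq\eta\,|z-a|^N\qquad
\text{for all } a\in\cA \text{ and } z\in W_a.$$
\end{lemma}

{\bf Proof of Lemma~\ref{lem:approx}.}
For $a\in\cA$, consider
$$\iota_a(z)=\prod_{b\in\cB\setminus\{a\}}
\Bigl(\frac{z-b}{a-b}\Bigr)^{k_b},$$
where the positive integer $k_b$ depends only on $|a-b|$. Then
$\iota_a(a)=1$, and the supremum of $|\iota_a-1|$ on $W_a$ is less
than $1$. On $W_b$, the factor indexed by $b$ has supremum less
than $1$, and a factor indexed by $b'$ has supremum at most $1$ if
$|a-b'|\geq|a-b|$. So if the exponents increase quickly enough with the
distance from $a$, then $|\iota_a|$ has supremum less than $1$ on $W_b$
for every $b\neq a$. Automorphisms over $E$ are isometries that fix $a$
and permute $\cB$, and therefore $\iota_a\in E[z]$.

Let $M\geq N$ be a power of $p$, and define
$$g=\sum_{a\in\cA}\Tr_{E/K}\bigl(g_a\,\iota_a^M\bigr)\in K[z].$$
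This polynomial lies in $\cS$. For $a\in\cA$, the difference $g-g_a$ is
the sum of $g_a(\iota_a-1)^M$ and $3D-1$ other terms. Each of these
$3D$ terms is a fixed polynomial times the $M$-th power of a polynomial
that vanishes at $a$ and has supremum less than $1$ on $W_a$. So $g$
satisfies the required inequalities when $M$ is large.

It remains to move the coefficients from $K$ into $F$. Consider the
polynomials over $K$, of degree at most $\deg g$, that lie in $\cS$ and
are congruent to $g_a$ modulo $(z-a)^N$ for each $a\in\cA$. These
conditions are linear equations over $F'$ in the coefficients. Since
$1,\xi,\ldots,\xi^{D-1}$ is a basis of both $F'/F$ and $E/K$, they are
equivalent to linear equations over $F$. Their solutions over $F$ are
therefore dense in their solutions over $K$. Any solution close enough
to $g$ satisfies the required inequalities.
\qed

\smallskip
Call a polynomial $g$ {\em good} if $\psi^{-1}\circ g\circ\psi$ is
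admissible. Apply Lemma~\ref{lem:approx} to the conjugates by $\psi$ of
the three polynomials
$$z/t,\qquad c+L^*(z),\qquad P(z-c),$$
at the points $\psi(0)$, $\psi(1)$, and $\psi(c)$, respectively. For
small $\eta$, the result is a good polynomial $g\in F[z]$. By
Section~\ref{ssec:wander}, every good polynomial satisfies
statement~(b) of the Theorem, with $U_k=\psi(V_{k,0})$.

\subsection{The end of the proof}
Since $g\in\cS$, we may write $g(z)=g_0(z^r)+zg'(z)$, with
$g_0\in F[z]$. We will change the first summand, which moves the
critical values but not the critical points.

For admissible $f$ and $|x|\leq|t|$, the inequalities \eqref{eq:adm}
give
$$f'(x)=1/t+O(1),\qquad f'(1+x)=\mu_0+O(1),\qquad
f'(c+x)=x^{\ell+e}+O(x^{N-1}).$$
So $\psi(c)$ is the only critical point of $g$ in the three disks $W_a$
with $a\in\cA$. Let $G\in F[z]$ be the quotient of $zg'(z)$ by the
highest power of the minimal polynomial of $\psi(c)$ that divides it.
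For $a\in\cA$, the polynomial $G$ has no zero in $W_a$, and hence
$|G/G(a)-1|$ has supremum less than $1$ there.

Apply Lemma~\ref{lem:approx} to the constants $1/G(a)$, and multiply
the result by $G$. We obtain a multiple $H\in F[z]$ of $G$ such that,
for each $a\in\cA$, we have $H(a)=1$ and $|H-1|$ has supremum less
than $1$ on $W_a$. For a power $M\geq N$ of $p$, define
$$\phi(z)=H(z)^Mg_0(z^r)+zg'(z)\in F[z].$$
Then $\phi\in\cS$, $\phi'=g'\neq 0$, and
$\phi-g=(H-1)^Mg_0(z^r)$. Hence $\phi$ is good when $M$ is large, and
so it satisfies statement~(b).

Each finite critical point of $\phi$ is either a zero of $G$ or a
conjugate of $\psi(c)$. At a zero of $G$, both $H$ and $zg'$ vanish, and
hence so does $\phi$. This applies to $z=0$ in particular, so $0$ is
fixed. The conjugates of $\psi(c)$ are mapped to conjugates of the
fixed point $\psi(0)$, and those are fixed as well. Finally, $\infty$
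is fixed. This proves statement~(a).

For statement~(c), let
$$\Theta(z)=t^{(e+r)s_0}\prod_{b\in\cB}(z-b)^M\in F[z].$$
If $R(z)=R_0(z^r)+zR_1(z^r)$ has coefficients in $\ints$, then
$\Theta R\in\cS$. Because all the disks $W_b$ lie in $\ints$, we also
have $|\Theta(z)R(z)|\leq\delta|z-a|^N$ on $W_a$ for each $a\in\cA$. By
the ultrametric inequality, $\phi+\Theta R$ is good, and statement~(c)
follows.
\qed

\end{document}
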